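\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,amsthm}

\title[Carbery's Rectangle Problem in $\mathbb{R}^2$]{A Negative Answer to Carbery's Rectangle Problem in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
For every small $\alpha>0$ we construct an open subset of the unit square of measure $\alpha$ such that every axis-parallel rectangle with corners in the set has area $O(\alpha^2/\log\log\log(1/\alpha))$. This answers a question of Carbery, Christ and Wright in the negative. The $T^*T$ method always supplies a rectangle of area $\gtrsim\alpha^2/\log(1/\alpha)$, and the question was whether the logarithm can be removed. We sort the differences of points on a parabola by the slope of the chord. We do this over a tower of finite fields and give each scale its own set of slopes. As a complement, we show that the loss is $O(\log(2m))$ when every horizontal slice consists of at most $m$ intervals.
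\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Main result}
For a Borel set $E\subset[0,1]^2$, let $|E|$ be its Lebesgue measure and define
\[
R_E:=\sup\bigl\{|x-x'|\,|y-y'|:\ \{x,x'\}\times\{y,y'\}\subset E\bigr\}.
\]
Thus $R_E$ is the supremum of the areas of the axis-parallel rectangles whose four corners lie in $E$. Carbery, Christ and Wright \cite{CCW} proved that
\begin{equation}\label{logloss}
R_E\gtrsim\frac{|E|^2}{\log(2/|E|)}.
\end{equation}
The exponent $2$ cannot be lowered. They asked whether the logarithm is needed. The question is often called \emph{Carbery's rectangle problem}, and it appears in Green's list of open problems \cite{Green}.

\begin{problem}[Carbery's Rectangle Problem]\label{carbery}
Is there an absolute constant $c>0$ such that $R_E\ge c|E|^2$ for every open set $E\subset[0,1]^2$?
\end{problem}

We show that there is no such constant. To state the result, put
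\[
\Lambda(t):=\log_3\log_3\log_3t,\qquad t_0:=3^{3^9},
\]
so that $\Lambda(t)\ge2$ for $t\ge t_0$.

\begin{theorem}[Main Theorem]\label{main}
For every $0<\alpha\le1/t_0$ there is an open set $E\subset[0,1]^2$ with $|E|=\alpha$ and
\begin{equation}\label{maineq}
R_E\le\frac{365\,\alpha^2}{\Lambda(1/\alpha)}.
\end{equation}
\end{theorem}

Any such family of examples has unbounded complexity. We write $E_y:=\{x:(x,y)\in E\}$, and we count a point as an interval.

\begin{theorem}\label{complexitythm}
Let $\mathcal S_m$ be the class of Borel sets $E\subset[0,1]^2$ such that every $E_y$ is a union of at most $m$ intervals.
\begin{enumerate}
\item Every $E\in\mathcal S_m$ satisfies $|E|^2\le16\log(1+2m)\,R_E$.
\item If $m\ge t_0$, some nonempty open $E\in\mathcal S_m$ satisfies $|E|^2\ge\frac1{41}\Lambda(m)\,R_E$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} settles Problem \ref{carbery}. It does not determine the exact size of the loss in \eqref{logloss}, which lies between $\log\log\log(1/|E|)$ and $\log(1/|E|)$.

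\subsection{Related historical background}
Problem \ref{carbery} comes from the study of van der Corput and sublevel set estimates in several variables \cite{CCW}. Suppose that $\partial_x\partial_yu\ge1$ on the unit square, and let $E=\{|u|\le\varepsilon\}$. Integrating $\partial_x\partial_yu$ over a rectangle gives $R_E\le4\varepsilon$. Hence \eqref{logloss} yields $|E|\lesssim\sqrt{\varepsilon\log(1/\varepsilon)}$ for small $\varepsilon$, and a positive answer to Problem \ref{carbery} would have removed this logarithm too. Theorem \ref{main} closes that route. We do not claim that our sets are sublevel sets, and we do not decide whether the sublevel set estimate itself needs the logarithm.

The closest earlier result we know is due to Katz \cite{Katz}. He proved $|E|\lesssim\lambda^{1/2}$ when $R_E\le\lambda$ and, in addition, $E$ does not contain the corners of an axis-parallel, possibly self-crossing hexagon of unsigned area greater than $\lambda$. By Theorem \ref{main}, the additional assumption cannot be dropped. Related covering and density questions are studied by Keleti \cite{Keleti}. The problem is also a metric version of the Zarankiewicz problem, whose extremal examples come from finite planes \cite{KST,Reiman}. These examples match the exponent in \eqref{logloss}; see Subsection \ref{oneparabola}. We know of no earlier family with $R_E/|E|^2\to0$.

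A parallel question arises for the Mizohata--Takeuchi conjecture. Cairo \cite{Cairo} showed that it fails by a logarithm for general weights. For indicator functions of planar semialgebraic sets, Hao, Wang and Zhang \cite{HWZ} obtained it with a logarithmic loss from the $T^*T$ method and the stationary set estimate of \cite{BGZZ}, and then removed the loss.

\subsection{Proof outline}\label{outline}
Let $Tf(x):=\int_0^1 1_E(x,y)f(y)\,dy$. The kernel of $T^*T$ is
\[
K_E(y,y'):=|E_y\cap E_{y'}|.
\]
Any two points of $E_y\cap E_{y'}$ span a rectangle of height $|y-y'|$. The measure of a subset of $\R$ is at most its diameter, so
\begin{equation}\label{kernel}
K_E(y,y')\le\min\Bigl\{|E_y|,\frac{R_E}{|y-y'|}\Bigr\}.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|E|^2\le\|T1\|_{L^2}^2=\iint K_E(y,y')\,dy\,dy'.
\end{equation}
Integrating \eqref{kernel} gives \eqref{logloss}. Each dyadic range of $|y-y'|$ contributes $O(R_E)$.

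The kernel bound in \cite{HWZ} has the same form as \eqref{kernel}, and it loses a logarithm for the same reason. There the kernel is a Fourier transform evaluated at the difference of two points of a convex curve. The authors factor this difference as
\begin{equation}\label{chord}
\bigl(h-h',\gamma(h)-\gamma(h')\bigr)=(h-h')\bigl(1,\varphi(h,h')\bigr),
\end{equation}
where $\varphi$ is the slope of the chord, and they cut the operator according to the value of $\varphi$. They also use that confining $h$ and $h'$ to an arc confines $\varphi$ to the slopes of that arc.

In our construction a similar decomposition serves to build an operator rather than to estimate one. Our sets have the form $\{v+w\in A\}$ in a finite abelian group. Then $K_E$ counts representations as a difference of two elements of $A$, and rectangles correspond to parallelograms in $A$. We want many ranges of $|y-y'|$ to contribute to \eqref{CS}, so $A$ will be a union of pieces $A_1,\dots,A_n$ at very different scales. There are three steps.

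First, $A_l$ is a thickened arc of the parabola over the $l$-th field in a tower. The trace is linear over the smaller field, so the factorization \eqref{chord} survives when a fine piece is viewed at the resolution of a coarse one. We give the arcs disjoint sets of slopes, of densities $\phi_1,\dots,\phi_n$. Chords of different arcs then never coincide.

Second, a chord of one arc may still equal the difference between points of two other arcs. We prevent this by attaching a different label to each piece. The labels of the first $l$ pieces take up space, and they enlarge the rectangles at the $l$-th scale by a factor of about $l$. The result is
\begin{equation}\label{numerology}
\frac{R_E}{|E|^2}\lesssim\frac{\max_l\,l\phi_l}{(\phi_1+\dots+\phi_n)^2},\qquad\phi_1+\dots+\phi_n\le1.
\end{equation}

Third, we choose the densities. Equal densities gain nothing in \eqref{numerology}. The choice $\phi_l\sim1/(l\log n)$ gains a factor $\log n$, because the harmonic series diverges. The tower has doubly exponential size in $n$, which accounts for the other two logarithms in \eqref{maineq}.

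\subsection{Organization of the paper}
Section \ref{background} records the facts we need about traces and semialgebraic sets. Section \ref{examples} discusses the basic examples and the limits of the construction. Section \ref{bounded} proves Theorem \ref{complexitythm}(1). Section \ref{reduction} reduces Theorems \ref{main} and \ref{complexitythm}(2) to a statement about parallelograms, Theorem \ref{discrete}. Section \ref{parallelograms} carries out the construction and reduces Theorem \ref{discrete} to a choice of slopes and labels, which is made in Section \ref{partition}.

\subsection{Sources of the ideas}
The argument leading to \eqref{logloss} is from \cite{CCW}. From \cite{HWZ} we take the idea, used in Theorem \ref{complexitythm}(1), that bounded complexity should control the logarithm in the Schur test. Their oscillatory integral estimates are not needed here. The use of a parabola over a finite field as a Sidon set goes back to Erd\H{o}s and Tur\'an \cite{ET}. Using a leading digit to match the largest terms of an additive quadruple, as in Lemma \ref{adjacent}, is familiar from the infinite Sidon sets of Ruzsa \cite{Ruzsa} and Cilleruelo \cite{Cilleruelo}. Theorem \ref{complexitythm}(1) is elementary, and versions of it may well be known.

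\bigskip
\section{Background in finite fields and semialgebraic geometry}\label{background}

For finite fields $K\subset L$, the trace is
\[
\Tr_{L/K}(x):=\sum_{i=0}^{[L:K]-1}x^{|K|^i}.
\]

\begin{theorem}[{\cite[Theorems 2.23 and 2.26]{LN}}]\label{trace}
Let $K\subset L\subset M$ be finite fields.
\begin{enumerate}
\item $\Tr_{L/K}$ is a $K$-linear map from $L$ onto $K$.
\item $\Tr_{L/K}(x)=[L:K]\,x$ for $x\in K$.
\item $\Tr_{M/K}=\Tr_{L/K}\circ\Tr_{M/L}$.
\end{enumerate}
\end{theorem}

Given a finite field $\K_0$ of characteristic $3$, we fix a tower
\[
\K_0\subset\K_1\subset\dots\subset\K_n,\qquad[\K_l:\K_{l-1}]=3.
\]
For $k\le l$ we write $\Tr_{l,k}:=\Tr_{\K_l/\K_k}$, so $\Tr_{l,l}$ is the identity. Parts (2) and (3) of Theorem \ref{trace} give
\begin{equation}\label{vanish}
\Tr_{l,0}(x)=0\qquad\text{for }x\in\K_{l-1},\ 1\le l\le n.
\end{equation}

As in \cite{BGZZ,HWZ}, a semialgebraic set has complexity at most $k$ if it is described by sign conditions on $s$ polynomials of degree at most $D$, with $sD\le k$.

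\begin{lemma}\label{slices}
A semialgebraic set $E\subset[0,1]^2$ of complexity at most $k$ belongs to $\mathcal S_{2k+1}$.
\end{lemma}

\begin{proof}
Restrict the polynomials to a horizontal line. Those which do not vanish identically have at most $k$ roots in total. These roots divide the line into at most $2k+1$ points and open intervals, on each of which all signs are constant.
\end{proof}

\bigskip
\section{Some examples and cautions}\label{examples}

This section is motivation, and the proofs do not depend on it.

\subsection{The diagonal strip}
Let $E=\{(x,y)\in(0,1)^2:|x-y|<\delta\}$ with $\delta$ small. Then $|E|\sim\delta$. Both sides of a rectangle with corners in $E$ have length at most $2\delta$, so $R_E\lesssim|E|^2$. Here all of the integral in \eqref{CS} comes from $|y-y'|<2\delta$.

\subsection{One parabola}\label{oneparabola}
Let $\K$ be a field of odd order $Q$, and let $A=\{(h,h^2):h\in\K\}$. Divide $[0,1]$ into $Q^2$ equal open intervals $I_v$, indexed in any way by $v\in\K^2$, and put
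\[
E=\bigcup_{v+w\in A}I_v\times I_w.
\]
Then $|E|=1/Q$. For the parabola, \eqref{chord} reads
\[
(h,h^2)-(h',h'^2)=(h-h')(1,h+h').
\]
A nonzero difference determines $h-h'$ and $h+h'$, and hence both points. So every parallelogram in $A$ has a zero side. Every rectangle with corners in $E$ therefore has a side of length at most $Q^{-2}$, and $R_E\le|E|^2$.

In this example the integral in \eqref{CS} comes mostly from $|y-y'|\sim1$. The parameter $Q$ is free, and this is what will let us superimpose many examples at different scales.

\subsection{Several parabolas}
Put $M=\max_l l\phi_l$ in \eqref{numerology}. If all the $\phi_l$ are equal, then $M=\sum_l\phi_l\le1$, and the right side of \eqref{numerology} is at least $1$. In general $\sum_l\phi_l\le M(1+\log n)$, so
\[
\frac{M}{(\sum_l\phi_l)^2}\ge\frac{M}{\sum_l\phi_l}\ge\frac1{1+\log n}.
\]
Thus the densities must be unequal, and $\log n$ is the most that \eqref{numerology} can gain. Remark \ref{needlabels} explains why the labels cannot simply be left out.

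\bigskip
\section{Sets of bounded complexity}\label{bounded}

We prove Theorem \ref{complexitythm}(1). Let $E\in\mathcal S_m$, and write $\alpha=|E|$ and $R=R_E$. We may assume $\alpha>0$. Then $R>0$ by \eqref{kernel} and \eqref{CS}.

\subsection{Off diagonal estimate}
Put $\delta=\alpha/(4m)$ and
\[
F:=\bigl\{(x,y)\in E:\ |E_y\cap(x-\delta,x+\delta)|=2\delta\bigr\}.
\]
This is a Borel set by Fubini's theorem. Each interval of $E_y$ loses measure at most $2\delta$ in passing to $F_y$. Hence $|F|\ge\alpha-2m\delta=\alpha/2$.

If $F_y\cap F_{y'}\ne\emptyset$, then $K_E(y,y')\ge2\delta$. So \eqref{kernel} shows that
\[
K_F(y,y')=0\qquad\text{when }|y-y'|>D:=\frac{R}{2\delta}=\frac{2mR}{\alpha}.
\]

\subsection{Near diagonal estimate}
For $a\ge0$ and $t>0$ we have $\min\{a,R/t\}\le2aR/(R+at)$. Since $K_F\le K_E$, it follows from \eqref{kernel} that
\[
\int_0^1K_F(y,y')\,dy'\le2\int_0^D\frac{2|E_y|R}{R+|E_y|t}\,dt=4R\log\Bigl(1+\frac{2m|E_y|}{\alpha}\Bigr).
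\]
Apply \eqref{CS} to $F$, and then Jensen's inequality in $y$. We obtain
\[
\frac{\alpha^2}{4}\le|F|^2\le4R\log(1+2m),
\]
which proves Theorem \ref{complexitythm}(1).

In particular, by Lemma \ref{slices}, semialgebraic sets of complexity at most $k$ satisfy $R_E\gtrsim|E|^2/\log(2+k)$.

\bigskip
\section{Reduction to parallelograms}\label{reduction}

\subsection{From a vector space to the square}

\begin{definition}
A \emph{filtered space} is a finite vector space $V$ over $\F_3$ together with a chain of subspaces $\{0\}=V_0\subset V_1\subset\dots\subset V_d=V$. For $v\in V$, let $\|v\|$ be the cardinality of the smallest $V_i$ containing $v$. In particular $\|0\|=1$ and $\|-v\|=\|v\|$. For a nonempty set $A\subset V$, define
\[
\rho(A):=\max\bigl\{\|s\|\,\|t\|:\ a,\ a+s,\ a+t,\ a+s+t\in A\text{ for some }a\bigr\}.
\]
We call such a quadruple a \emph{parallelogram} with sides $s$ and $t$. Its vertices need not be distinct.
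\end{definition}

For finite sets, $|\cdot|$ denotes cardinality.

\begin{proposition}\label{transfer}
Let $A$ be a nonempty subset of a filtered space $V$. Then there is an open set $E\in\mathcal S_{|A|}$ with
\[
|E|=\frac{|A|}{|V|},\qquad R_E\le\frac{\rho(A)}{|V|^2}=\frac{\rho(A)}{|A|^2}\,|E|^2.
\]
\end{proposition}

\begin{proof}
Choose a basis $e_1,e_2,\dots$ of $V$ such that each $V_i$ is spanned by an initial segment of it. For $v=\sum_jv_je_j$ with $v_j\in\{0,1,2\}$, put
\[
\nu(v):=\sum_jv_j3^{j-1},\qquad I_v:=\Bigl(\frac{\nu(v)}{|V|},\frac{\nu(v)+1}{|V|}\Bigr).
\]
The $I_v$ are disjoint subintervals of $[0,1]$. The map $\nu$ sends each coset of $V_i$ onto a block of $|V_i|$ consecutive integers. Therefore
\begin{equation}\label{distance}
|x-x'|\le\frac{\|v'-v\|}{|V|}\qquad\text{for }x\in I_v,\ x'\in I_{v'}.
\end{equation}
This includes the case $v=v'$.

Define
\[
E:=\bigcup_{v+w\in A}I_v\times I_w.
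\]
It is a disjoint union of $|A||V|$ open squares of area $|V|^{-2}$. Each nonempty horizontal slice consists of $|A|$ intervals.

Suppose that $\{x,x'\}\times\{y,y'\}\subset E$, where $x\in I_v$, $x'\in I_{v'}$, $y\in I_w$ and $y'\in I_{w'}$. Then $v+w$, $v'+w$, $v+w'$, $v'+w'$ form a parallelogram in $A$ with sides $v'-v$ and $w'-w$. By \eqref{distance}, $|x-x'||y-y'|\le\rho(A)/|V|^2$.
\end{proof}

\subsection{The discrete statement}
The last two sections prove the following.

\begin{theorem}\label{discrete}
Let $G=3^r$, where $r\ge0$ is an integer. There are a filtered space $V$ and a nonempty set $A\subset V$ such that
\[
\rho(A)\le\frac{27}{4G}\,|A|^2,\qquad\max\Bigl\{|A|,\frac{|V|}{|A|}\Bigr\}\le3^{3^{3^{G+1}}}.
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{complexitythm}(2), assuming Theorem \ref{discrete}]
Let $t\ge t_0$, and let $G$ be the largest power of $3$ with $G\le\Lambda(t)-1$. Then $G\ge1$ and $3G>\Lambda(t)-1\ge\Lambda(t)/2$. Theorem \ref{discrete} provides $A\subset V$ with
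\begin{equation}\label{chosen}
\frac{\rho(A)}{|A|^2}\le\frac{81}{2\Lambda(t)},\qquad|A|\le t,\qquad\frac{|A|}{|V|}\ge\frac1t.
\end{equation}
Taking $t=m$ and applying Proposition \ref{transfer} proves Theorem \ref{complexitythm}(2).

For Theorem \ref{main}, take $t=1/\alpha$. By \eqref{chosen} there is an integer $j\ge0$ with
\[
\alpha\le3^{-j}|A|/|V|<3\alpha.
\]
Regard $V$ as a subspace of $V'=V\times\F_3^j$, and append $V'$ to the chain. The sides of every parallelogram in $A$ lie in $V$, so $\rho(A)$ is unchanged. Proposition \ref{transfer}, applied in $V'$, gives an open set $E'$ with $\alpha\le|E'|<3\alpha$ and
\[
R_{E'}\le\frac{81}{2\Lambda(1/\alpha)}(3\alpha)^2\le\frac{365\,\alpha^2}{\Lambda(1/\alpha)}.
\]
Finally, choose $\tau$ so that the open set $E=E'\cap\{x<\tau\}$ has measure exactly $\alpha$. Clearly $R_E\le R_{E'}$.
\end{proof}

\bigskip
\section{Estimates of the parallelograms}\label{parallelograms}

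\subsection{Setup}

\begin{definition}\label{system}
An \emph{admissible system} consists of
\begin{enumerate}
\item a finite field $\K_0$ of characteristic $3$, and pairwise disjoint nonempty affine $\F_3$-subspaces $S_1,\dots,S_n\subset\K_0\setminus\{0\}$;
\item a finite vector space $C$ over $\F_3$, and distinct vectors $c_1,\dots,c_n\in C$, called \emph{labels}.
\end{enumerate}
We write $\phi_l:=|S_l|/|\K_0|$ and $C_l:=\operatorname{span}(c_1,\dots,c_l)$.
\end{definition}

In this section we prove the precise form of \eqref{numerology}.

\begin{theorem}\label{construction}
Given an admissible system, put $Q=|\K_0|^{3^n}$. There are a filtered space $V$ and a set $A\subset V$ with
\[
|V|=|C|\,Q^2,\qquad|A|=Q\sum_{l=1}^n\phi_l,\qquad\rho(A)\le3Q^2\max_{1\le l\le n}|C_l|\,\phi_l.
\]
\end{theorem}

Take the tower $\K_0\subset\dots\subset\K_n$ of Section \ref{background}, so that $|\K_n|=Q$. Let $U_l:=S_l-S_l$ be the linear subspace parallel to $S_l$. For $1\le l\le n$, define
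\[
J_l:=\{h\in\K_l:\Tr_{l,0}h\in S_l\},\qquad W_l:=\{h\in\K_l:\Tr_{l,0}h\in U_l\}.
\]
The trace is surjective, so $J_l$ is a coset of the $\F_3$-subspace $W_l$, and $|J_l|=\phi_l|\K_l|$. Since $0\notin S_l$, we have $J_l\ne W_l$. Hence the $\F_3$-span of $J_l$ is
\[
H_l:=W_l\cup J_l\cup(-J_l),\qquad|H_l|=3\phi_l|\K_l|.
\]
By \eqref{vanish},
\begin{equation}\label{nested}
J_k\subset H_k\subset\K_k\subset W_l\subset H_l\qquad\text{for }1\le k<l\le n.
\end{equation}

Let $V:=C\times\K_n\times\K_n$, and define
\[
A_l:=\bigl\{(c_l,h,z):\ h\in J_l,\ z\in\K_n,\ \Tr_{n,l}z=h^2\bigr\},\qquad A:=\bigcup_{l=1}^nA_l.
\]
The sets $A_l$ are disjoint because their labels differ. We say that the points of $A_l$ have \emph{level} $l$. For each $h\in J_l$ there are $Q/|\K_l|$ choices of $z$. Thus
\begin{equation}\label{size}
|A_l|=\phi_lQ.
\end{equation}

To define the filtration, put
\[
N_l:=\{0\}\times\{0\}\times\ker\Tr_{n,l},\qquad M_l:=C_l\times H_l\times\K_n.
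\]
One should think of $|N_l|$ as the thickness of the $l$-th arc, and of $|M_l|$ as the diameter of the first $l$ arcs together. Transitivity of the trace and \eqref{nested} give the chain
\begin{equation}\label{chain}
\{0\}=N_n\subset N_{n-1}\subset\dots\subset N_1\subset M_1\subset\dots\subset M_n\subset V.
\end{equation}
This is our filtration. We have
\begin{equation}\label{contain}
A_1\cup\dots\cup A_l\subset M_l
\end{equation}
and
\begin{equation}\label{product}
|N_l|\,|M_l|=\frac{Q}{|\K_l|}\cdot|C_l|\cdot3\phi_l|\K_l|\cdot Q=3Q^2|C_l|\,\phi_l.
\end{equation}

\subsection{Chords at different levels}
The next lemma is where we use the factorization \eqref{chord}.

\begin{lemma}\label{chords}
Let $k\le l$. Suppose that $a,a+s\in A_l$ and $b,b+s\in A_k$. Then $s\in N_l$ or $b-a\in N_l$.
\end{lemma}

\begin{proof}
Write $a=(c_l,h,z)$, $b=(c_k,h',z')$ and $s=(0,u,w)$. Then $h,h+u\in J_l$ and $h',h'+u\in J_k$. In particular, $u\in\K_k$. Denote the slopes of the two chords by
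\[
\varphi:=h+(h+u)\in\K_l,\qquad\varphi':=h'+(h'+u)\in\K_k.
\]
Subtracting the equations that define $A_l$, and likewise those that define $A_k$, we get
\begin{equation}\label{twochords}
\Tr_{n,l}w=u\varphi,\qquad\Tr_{n,k}w=u\varphi'.
\end{equation}
If $u=0$, the first identity says that $s\in N_l$.

Suppose $u\ne0$. Apply $\Tr_{l,k}$ to the first identity in \eqref{twochords}. Since $u\in\K_k$, Theorem \ref{trace} gives $\Tr_{n,k}w=u\Tr_{l,k}\varphi$. Comparing with the second identity and dividing by $u$, we obtain
\begin{equation}\label{sameslope}
\Tr_{l,k}\varphi=\varphi',
\end{equation}
and hence $\Tr_{l,0}\varphi=\Tr_{k,0}\varphi'$. Every affine subspace $S$ over $\F_3$ satisfies $S+S=-S$. Therefore
\[
\Tr_{l,0}\varphi\in-S_l,\qquad\Tr_{k,0}\varphi'\in-S_k.
\]
The sets $S_1,\dots,S_n$ are disjoint, so $k=l$.

Now \eqref{sameslope} reads $2h+u=2h'+u$, and so $h=h'$. It follows that $b-a=(0,0,z'-z)$ with $\Tr_{n,l}(z'-z)=h'^2-h^2=0$. Thus $b-a\in N_l$.
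\end{proof}

\subsection{General case}
It remains to bring an arbitrary parallelogram into the form treated in Lemma \ref{chords}.

\begin{lemma}\label{adjacent}
Let $l$ be the largest level among the vertices of a parallelogram in $A$. Then two adjacent vertices have level $l$.
\end{lemma}

\begin{proof}
Let $\chi:H_l\to\F_3$ be the linear functional which equals $0$ on $W_l$ and $1$ on $J_l$. Extend it to $M_l$ by $\chi(c,h,z):=\chi(h)$. By \eqref{nested}, $\chi$ equals $1$ on $A_l$ and $0$ on $A_k$ for $k<l$. By linearity, the vertices satisfy
\[
\chi(a)+\chi(a+s+t)=\chi(a+s)+\chi(a+t).
\]
Each side counts, modulo $3$, the vertices of level $l$ on one diagonal. Both counts lie in $\{0,1,2\}$, so they are equal as integers. One of them is positive, and hence both are. Finally, each vertex of one diagonal is adjacent to each vertex of the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
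The formula for $|V|$ is clear, and the formula for $|A|$ follows from \eqref{size}.

Consider a parallelogram $a,a+s,a+t,a+s+t$ in $A$, and let $l$ be the largest level of a vertex. Renaming the vertices replaces $(s,t)$ by $(\pm s,\pm t)$ or $(\pm t,\pm s)$, which does not change $\|s\|\|t\|$. So by Lemma \ref{adjacent} we may assume that $a,a+s\in A_l$.

The first coordinate of $s$ is then zero. Hence $a+t$ and $a+t+s$ have the same label. The labels are distinct, so these two points have the same level $k\le l$. Lemma \ref{chords}, with $b=a+t$, shows that one of $s,t$ lies in $N_l$. By \eqref{contain}, both lie in $M_l$. Using \eqref{product}, we conclude that
\[
\|s\|\,\|t\|\le|N_l|\,|M_l|=3Q^2|C_l|\,\phi_l.\qedhere
\]
\end{proof}

\begin{remark}\label{needlabels}
The labels are essential to this proof. Let $A_l'\subset\K_n^2$ be obtained from $A_l$ by deleting the first coordinate, and let $1\le j<k<l$. Take $(h_j,z_j)\in A_j'$ and $(h_k,z_k)\in A_k'$, and put $u=h_k-h_j$. By varying $z_j$, we see that $A_k'-A_j'$ contains every $(u,w)$ with $\Tr_{n,j}w=\Tr_{n,j}(z_k-z_j)$.

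Since $u\notin\K_j$, the map $h\mapsto(\Tr_{l,j}h,\Tr_{l,j}(uh))$ sends $\K_l$ onto $\K_j^2$. So there is $h\in J_l$ with $\Tr_{l,j}(2uh+u^2)=\Tr_{n,j}(z_k-z_j)$. Any chord of $A_l'$ from $h$ to $h+u$ then belongs to $A_k'-A_j'$. This gives a parallelogram whose sides both have nonzero $h$-coordinate, so neither side lies in any $N_i$.
\end{remark}

\bigskip
\section{A partition of the slopes}\label{partition}

By Theorem \ref{construction}, we need an admissible system in which the sets $S_l$ fill a fixed proportion of $\K_0$, while every $|C_l|\phi_l$ is small. The ternary digits of $l$ provide both the labels and the slopes.

\begin{lemma}\label{harmonic}
Let $G=3^r$ and $n=3^G-1$. There is an admissible system with $|\K_0|=3^{G+r}$, $|C|=3^G$, and
\[
\sum_{l=1}^n\phi_l=\frac23,\qquad\max_{1\le l\le n}|C_l|\,\phi_l\le\frac1G.
\]
\end{lemma}

\begin{proof}
Let $C=\F_3^G$. For $1\le l\le n$, write
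\[
l=\sum_{i=1}^Gc_{l,i}\,3^{i-1},\qquad c_{l,i}\in\{0,1,2\},
\]
and set $c_l:=(c_{l,1},\dots,c_{l,G})$. These vectors are distinct. Let $g(l)\in\{1,\dots,G\}$ be the number of ternary digits of $l$, so that $3^{g(l)-1}\le l<3^{g(l)}$. The vectors $c_1,\dots,c_l$ are supported on the first $g(l)$ coordinates. Hence
\[
|C_l|\le3^{g(l)}.
\]

Let $\K_0$ be the field of order $3^{G+r}$, and identify it, as a vector space over $\F_3$, with $\F_3^r\times\F_3^G$. Fix a bijection $\iota:\{1,\dots,G\}\to\F_3^r$, and define
\[
S_l:=\bigl\{(\iota(g(l)),x):\ x\in\F_3^G,\ x_i=c_{l,i}\text{ for }1\le i\le g(l)\bigr\}.
\]
This is an affine subspace. It does not contain $0$, because $c_{l,g(l)}\ne0$. A point of $S_l$ determines $g(l)$ through its first component, and then determines all the digits of $l$. So the sets $S_l$ are pairwise disjoint.

Finally,
\[
\phi_l=\frac{3^{G-g(l)}}{3^{G+r}}=\frac1{G\,3^{g(l)}}.
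\]
Thus $|C_l|\phi_l\le1/G$. There are $2\cdot3^{g-1}$ integers with exactly $g$ ternary digits, so
\[
\sum_{l=1}^n\phi_l=\sum_{g=1}^G\frac{2\cdot3^{g-1}}{G\,3^g}=\frac23.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
Apply Theorem \ref{construction} to the system of Lemma \ref{harmonic}. Then $|A|=\frac23Q$ and
\[
\rho(A)\le\frac{3Q^2}{G}=\frac{27}{4G}\,|A|^2.
\]
Both $|A|$ and $|V|/|A|=3^{G+1}Q/2$ are at most $3^{G+1}Q$. We have $r\le G$ and $n=3^G-1\ge2G$, so $4G\le3^n$. Therefore
\[
\log_3\bigl(3^{G+1}Q\bigr)=G+1+(G+r)3^n\le4G\cdot3^n\le3^{2n}\le3^{3^{G+1}}.
\]
This is the required bound on the size.
\end{proof}

By Section \ref{reduction}, this completes the proofs of Theorems \ref{main} and \ref{complexitythm}.

\end{document}
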